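\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=red]{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\lca}{\mathfrak{a}}
\newcommand{\chara}{\mathbf{1}}
\newcommand{\BA}{{\mathsf{BA}}}
\newcommand{\Gap}{{\mathsf{Gap}}}
\newcommand{\Good}{{\mathsf{Good}}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mlemma}[theorem]{Main Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{\bf Remark}
\numberwithin{equation}{section}

\begin{document}

\title{A short proof of Carleson's $\ve^2$-conjecture}
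\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an elementary, self-contained proof of the theorem of Jaye, Tolsa and Villa: on the boundary of a Jordan domain or of a two-sided corkscrew open set, the points where Carleson's $\ve^2$-square function is finite form a rectifiable set, and almost all of them are tangent points. The main step bounds the area of any triangle by the $\ve$-coefficients at its vertices.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A recurring theme in the theory of rectifiability, going back to Jones \cite{Jo} and to David and Semmes \cite{DS}, is that a set is regular when its deviations from flatness are square summable over the scales. Carleson's square function, which arose from the study of harmonic measure on the two sides of a curve \cite{Bi,BCGJ}, is a delicate instance of this theme. It looks at each circle separately, and does not compare what happens on different circles.

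Let $\Omega^+\subsetneq\R^2$ be open, with boundary $\Gamma$ and exterior $\Omega^-=\R^2\setminus\overline{\Omega^+}$. Given $x\in\R^2$ and $r>0$, let $I^\pm(x,r)$ be a longest open arc, possibly empty, in $\partial B(x,r)\cap\Omega^\pm$. Writing $\HH^1$ for one-dimensional Hausdorff measure, put
$$\ve(x,r)=\max_\pm\Big|\pi-\frac{\HH^1(I^\pm(x,r))}{r}\Big|,\qquad
\EE(x)^2=\int_0^1\ve(x,r)^2\,\frac{dr}r.$$

\begin{conjecture}[Carleson]\label{conj}
If $\Gamma$ is a Jordan curve, then its set of tangent points and the set $\{x\in\Gamma:\EE(x)<\infty\}$ differ by an $\HH^1$-null set.
\end{conjecture}

That $\EE$ is finite at almost every tangent point is classical \cite{Bi,BCGJ}. The other half of the conjecture was proved by Jaye, Tolsa and Villa in the following form. Tangents and corkscrews are defined in Section \ref{s:prelim}.

\begin{theorem}[{\cite[Theorem 1.2]{JTV}}]\label{t:main}
Suppose that $\Omega^+$ is a Jordan domain or a two-sided corkscrew open set. Then $G=\{x\in\Gamma:\EE(x)<\infty\}$ is rectifiable, and $\Gamma$ has a tangent at $\HH^1$-almost every point of $G$.
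\end{theorem}

As usual, a set is rectifiable if countably many Lipschitz images of $\R$ cover $\HH^1$-almost all of it. The purpose of this paper is to give a short proof of Theorem \ref{t:main} that uses only basic real analysis.

The analogous theorem for Jones' $\beta$-numbers is due to Bishop and Jones \cite{BJ}. It does not apply directly, because $\ve(x,\cdot)$ does not control flatness: it vanishes identically at the centre of a symmetric double spiral. The proof in \cite{JTV} deals with this in two stages. First, qualitative flatness is obtained by a compactness argument, which involves real analytic varieties and a careful study of limits of Jordan domains. Second, a square function estimate is proved on Lipschitz graphs with the Fourier transform and is transferred to $\Gamma$ through the construction of David--Semmes \cite{DS} and L\'eger \cite{Le}. Fleschler, Tolsa and Villa \cite{FTV} extended the theorem to higher dimensions by a more elaborate argument of the same kind; see the survey \cite{To}. We know of no other proofs. The related results in \cite{Ca,CET,CTV,TW} assume either Ahlfors regularity or power decay of the coefficients at every boundary point.

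Our starting point is that the coefficients at \emph{three} points do control flatness, and do so linearly. There are absolute constants $C,K$ such that, for every $\Omega^+$ and every triangle with vertices $x,y,z\in\R^2$ and diameter $d$,
\begin{equation}\label{e:intro}
\area(x,y,z)\le C\int_0^{Kd}\big(\ve(x,s)+\ve(y,s)+\ve(z,s)\big)\,s\,ds .
\end{equation}
The reason is as follows. If the right hand side is small, then $f=\chara_{\Omega^+}-\chara_{\Omega^-}$ is nearly odd about each vertex. Two point reflections compose to a translation, so $2(y-x)$ and $2(z-x)$ are nearly periods of $f$. At a somewhat larger scale, $f$ must then resemble the function equal to $\pm1$ on the two sides of a line, and the periods of such a function are all parallel. This is made precise in Main Lemma \ref{l:main1}. Since \eqref{e:intro} is linear in $\ve$, it can be squared and summed over the triangles that appear when one refines an inscribed polygon. This yields rectifiability (Main Lemma \ref{l:main2}), and neither stage of the earlier proof is needed.

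We have not found \eqref{e:intro} in the literature, but several other ideas below are borrowed. Approximate central symmetry is used as a source of flatness in the local symmetry condition of \cite{DS}. Refining a polygon and summing the errors by orthogonality is the method of \cite{Jo}, applied under a pointwise hypothesis in \cite{BJ}, and stopping at big angles comes from \cite{DS,Le}. Averaging the coefficients over the radius, and detecting an arc of $\Gamma$ by circles with two different centres, are both ideas of \cite{JTV}. From \cite{FTV} we take the coefficient $\sigma$ of Section \ref{s:smooth}, up to a bounded factor, and the plan of proving rectifiability and tangency in the $L^1$ sense before true tangency.

\section{Preliminaries}\label{s:prelim}

\subsection{Constants and notation}
The notation $A\lesssim B$ means $A\le CB$ with $C$ an absolute constant. We identify $\R^2$ with $\mathbb C$, write $v\cdot w$ for the real inner product, and write $dw$ for area measure. Balls are open. If $I$ is a closed interval, $|I|$ is its length and $\lambda I$ is the concentric closed interval of length $\lambda|I|$. A Lipschitz graph is the image under a rigid motion of the graph of a Lipschitz function $\R\to\R$.

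Since $\Omega^\pm$ are open, the functions $(x,r)\mapsto\HH^1(I^\pm(x,r))$ are lower semicontinuous. Hence $\ve$, $\EE$ and $G$ are Borel.

\subsection{Jordan domains and two-sided corkscrew open sets}
A Jordan domain is a component of the complement of a Jordan curve. We call $\Omega^+$ a two-sided corkscrew open set if there are $c,r_0>0$ such that, for all $x\in\Gamma$ and $0<r<r_0$, each of the sets $\Omega^\pm\cap\overline{B(x,r)}$ contains a ball of radius $cr$.\footnote{Both balls are required at every point of $\Gamma$, in agreement with the standing convention $\partial\Omega^+=\partial\Omega^-$ of \cite{JTV}. Without it, the upper half plane with the points $2^{-n}(k+i)$, $n\ge1$, $k\in\mathbb Z$, removed would be a counterexample to the theorem.}

\subsection{Cones and tangents}
For a unit vector $u$ and $0<b<1$, let
$$X_b(x,u)=\{w:|(w-x)\cdot u|>b\,|w-x|\}.$$
We say that $\Gamma$ has a tangent at $x\in\Gamma$ if some $u$ has the following property: for each $b\in(0,1)$ there is $r>0$ such that one component of $X_b(x,u)\cap B(x,r)$ lies in $\Omega^+$ and the other lies in $\Omega^-$. In particular, this truncated cone misses $\Gamma$.

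\section{A smoother square function}\label{s:smooth}

Throughout the paper,
$$f=\chara_{\Omega^+}-\chara_{\Omega^-},\qquad h(w)=\sgn(\im w).$$
On each circle we compare $f$ with the functions that equal $1$ on a semicircle and $-1$ on the opposite one, and then we average over the radius:
$$\sigma(x,s)=\min_{\alpha\in\R}\int_0^{2\pi}\big|f(x+se^{i\theta})-\sgn\sin(\theta-\alpha)\big|\,d\theta,
\qquad
\lca(x,r)=\frac1{r^2}\int_0^r\sigma(x,s)\,s\,ds.$$
Note that
\begin{equation}\label{e:shift}
\int_0^{2\pi}\big|\sgn\sin(\theta-\alpha)-\sgn\sin(\theta-\alpha')\big|\,d\theta\le4|\alpha-\alpha'|,
\end{equation}
with equality if $|\alpha-\alpha'|\le\pi$. So the minimum defining $\sigma$ is attained and equals the infimum over rational $\alpha$, and $\sigma$ is Borel. The coefficients $\ve,\sigma,\lca$ are unchanged when a similarity is applied to both $\Omega^\pm$ and the ball $B(x,r)$, and also when $\Omega^+$ and $\Omega^-$ are exchanged, that is, when $f$ is replaced by $-f$.

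\begin{lemma}\label{l:smooth}
The function $\lca(x,r)$ is bounded and is continuous in $x$, and $r^2\lca(x,r)$ is nondecreasing in $r$. Moreover $\sigma\le6\ve$, and for all $x\in\R^2$ and $R>0$,
\begin{equation}\label{e:hardy}
\lca(x,R)^2+\int_0^R\lca(x,r)^2\,\frac{dr}r\le\int_0^R\sigma(x,s)^2\,\frac{ds}s\le36\int_0^R\ve(x,s)^2\,\frac{ds}s.
\end{equation}
\end{lemma}

\begin{proof}
Boundedness and monotonicity are clear. Continuity follows from
$$r^2\,|\lca(x,r)-\lca(x',r)|\le\int_{B(0,r)}|f(x+w)-f(x'+w)|\,dw$$
and the continuity of translations in $L^1_{\rm loc}$.

Write $I^\pm=I^\pm(x,s)$, and let $S\subset\partial B(x,s)$ be a semicircle that contains $I^+$ or is contained in it. On $\partial B(x,s)$ we have $f=2\chara_{I^+}-1$, except on the complement of $I^+\cup I^-$, which has angular measure at most $2\ve(x,s)$. Also $\chara_{I^+}=\chara_S$ outside a set of angular measure at most $\ve(x,s)$. Thus $\sigma\le6\ve$.

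Finally, Cauchy--Schwarz gives $\lca(x,r)^2\le\frac1{2r^2}\int_0^r\sigma(x,s)^2s\,ds$. Using this at $r=R$, and also integrating it against $dr/r$ by Fubini, we get \eqref{e:hardy}.
\end{proof}

\section{The two main lemmas and the proof of the theorem}

Both main lemmas hold for an arbitrary open set $\Omega^+$. The first, proved in Part I, says that two nearby points with small coefficients determine the shape of $f$, and that three such points are almost collinear. Together with $\sigma\le6\ve$, it gives \eqref{e:intro}.

\begin{mlemma}\label{l:main1}
There is an absolute constant $K\ge1$ such that the following hold for all $x,y,z\in\R^2$.
\begin{enumerate}
\item Suppose that $0<|x-y|\le r$. Let $h_{x,y}$ equal $1$ on one side of the line through $x$ and $y$, and $-1$ on the other. Then
$$\min_\pm\frac1{r^2}\int_{B(x,r)}|f\mp h_{x,y}|\,dw\lesssim\Big(\frac{|x-y|}r\Big)^{1/2}+\frac r{|x-y|}\big(\lca(x,12r)+\lca(y,12r)\big).$$
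\item If $d>0$ and $\diam\{x,y,z\}\le d$, then
$$\area(x,y,z)\lesssim d^2\big(\lca(x,Kd)+\lca(y,Kd)+\lca(z,Kd)\big).$$
\end{enumerate}
\end{mlemma}

The second, proved in Part II, is a covering statement designed to be iterated.

\begin{mlemma}\label{l:main2}
There is an absolute constant $\delta>0$ with the following property. Let $E\subset\R^2$ be a compact set such that
\begin{equation}\label{e:small}
\int_0^{5K\diam E}\lca(x,r)^2\,\frac{dr}r\le\delta^2\quad\text{for all }x\in E.
\end{equation}
Then there are a Lipschitz graph $\Lambda$ and countably many compact sets $E_i\subset E$ with
$$E\subset\Lambda\cup\bigcup_iE_i\qquad\text{and}\qquad\sum_i\diam E_i\le\frac9{10}\diam E.$$
\end{mlemma}

\begin{proof}[\bf Proof of Theorem \ref{t:main} from the Main Lemmas]
\emph{Step 1: rectifiability.}
Let $E$ be a compact set satisfying \eqref{e:small}. Its compact subsets satisfy \eqref{e:small} too, so we can apply Main Lemma \ref{l:main2} to $E$, then to each $E_i$, and so on. This produces countably many Lipschitz graphs. For every $k$, the part of $E$ outside these graphs is covered by sets whose diameters add up to at most $(9/10)^k\diam E$. So that part is $\HH^1$-null.

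By Lemma \ref{l:smooth} and Fatou's lemma, the sets
$$\Big\{x\in\R^2:\int_0^{1/n}\lca(x,r)^2\,\frac{dr}r\le\delta^2\Big\},\qquad n\ge1,$$
are closed and cover $G$. The $n$-th set is a countable union of compact sets of diameter at most $1/(5Kn)$, and these satisfy \eqref{e:small}. Hence countably many Lipschitz graphs cover $\HH^1$-almost all of $G$.

\smallskip
\emph{Step 2: tangents in the $L^1$ sense.}
Apply Egorov's theorem on bounded pieces of these graphs. We find that, up to an $\HH^1$-null set, $G$ is a countable union of Borel sets $F$, each contained in a Lipschitz graph and satisfying
\begin{equation}\label{e:unif}
\lim_{r\to0}\,\sup_{y\in F}\int_0^r\ve(y,s)^2\,\frac{ds}s=0.
\end{equation}
Fix such an $F$. By \eqref{e:hardy}, $\lca(\cdot,r)\to0$ uniformly on $F$ as $r\to0$.

For $\HH^1$-almost every $x\in F$, the projection of $x$ to the base of the graph is both a point of differentiability of the defining function and a density point of the projection of $F$. We show that $\Gamma$ has a tangent at each such $x$. After a rigid motion, $x=0$ and the tangent line to the graph at $0$ is the real axis. By density, we can choose points $y_r\in F$, for $r>0$, such that
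$$y_r/r\to1\quad\text{as }r\to0.$$

Put $f_r(w)=f(rw)$. Fix $\lambda\in(0,1)$ and apply Main Lemma \ref{l:main1}(1) with the points $0$, $y_{\lambda r}$ and the radius $r$. The line through these points tends to the real axis, so
$$\limsup_{r\to0}\,\min_\pm\int_{B(0,1)}|f_r\mp h|\,dw\lesssim\lambda^{1/2}.$$
As $\lambda$ is arbitrary, the left hand side is zero. Therefore the continuous function $r\mapsto\int_{B(0,1)}f_rh\,dw$ tends to $\pi$ in modulus, and so it has constant sign for small $r$. Reflecting in the real axis if necessary, we get $f_r\to h$ in $L^1(B(0,1))$. By scaling,
\begin{equation}\label{e:L1}
f_r\to h\quad\text{in }L^1_{\rm loc}(\R^2)\text{ as }r\to0.
\end{equation}

\smallskip
\emph{Step 3: true tangents.}
It suffices to show that each cone $X_b(0,i)$ misses $\Gamma$ near $0$. Indeed, $f$ is then constant on each component of the truncated cone, and by \eqref{e:L1} the constant is $1$ on the upper component and $-1$ on the lower one.

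Suppose instead that there are $p_j\in\Gamma\setminus\{0\}$ with $r_j=|p_j|\to0$ and $p_j/r_j\to p\notin\R$. We assume that $\im p>0$; in the other case the roles of $\Omega^+$ and $\Omega^-$ are exchanged. Let $B=B(p,\frac12\im p)$, and let $\Gamma_j$, $I_j^+$, $\ve_j$ be the objects associated with the open set $r_j^{-1}\Omega^+$.

If $\Omega^+$ is a two-sided corkscrew open set, then for large $j$ the ball $B$ contains a ball of radius $\frac c4\im p$ on which $f_{r_j}=-1$. Since $h=1$ on $B$, this contradicts \eqref{e:L1}.

Now let $\Omega^+$ be a Jordan domain. For large $j$ the curve $\Gamma_j$ passes through $p_j/r_j\in B$ and through $0\notin\overline B$. So it contains an arc $\gamma_j\subset\overline B$ from $p_j/r_j$ to a point $q_j\in\partial B$. Passing to a subsequence, $q_j\to q\ne p$. A point of the upper half plane is determined by its distances to $0$ and $1$, so $|p-\xi|\ne|q-\xi|$ for some $\xi\in\{0,1\}$. Set $\xi_j=0$ if $\xi=0$, and $\xi_j=y_{r_j}/r_j$ if $\xi=1$. Then $\xi_j\to\xi$ and $r_j\xi_j\in F$.

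Fix a compact interval $J$ of positive length lying strictly between $|p-\xi|$ and $|q-\xi|$. For large $j$, the arc $\gamma_j$ meets $\partial B(\xi_j,s)$ for every $s\in J$, because it is connected. On the other hand, \eqref{e:unif} and \eqref{e:L1} give
$$\int_J\Big(\ve_j(\xi_j,s)^2+\int_0^{2\pi}\big|f_{r_j}(\xi_j+se^{i\theta})-\sgn\sin\theta\big|\,d\theta\Big)\,ds\to0.$$
Choose $s_j\in J$ along which the integrand tends to zero. The angular measure of the arc $I_j^+(\xi_j,s_j)$ tends to $\pi$. Since $f_{r_j}=1$ on this arc, the angular measure of its part in the lower semicircle tends to $0$. Hence, for each $\tau>0$ and all large $j$, the arc contains $\xi_j+s_je^{i\theta}$ for all $\theta\in[\tau,\pi-\tau]$. As $\im\xi_j\to0$, it contains $\overline B\cap\partial B(\xi_j,s_j)$ for large $j$, and therefore a point of $\gamma_j$. This is impossible, since $I_j^+(\xi_j,s_j)$ is disjoint from $\Gamma_j$.
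\end{proof}

\begin{rem}
The proofs of the Main Lemmas use only that $f$ is Borel and $|f|\le1$. So Step 1 shows that $\{x:\int_0^1\sigma(x,s)^2\,ds/s<\infty\}$ is rectifiable for any two disjoint Borel sets $\Omega^\pm\subset\R^2$. This is the planar case of \cite[Theorem A]{FTV}, because the coefficient $\ve_1$ used there satisfies $\ve_1\le\sigma\le2\ve_1$.
\end{rem}

\part*{Part I: Flatness via symmetries}

\section{Approximate periods}

The functions $\sgn\sin(\theta-\alpha)$ change sign under a half turn, and by \eqref{e:shift} they change little under a small rotation. Comparing $f$ with the best such function on each circle centred at $x$, and integrating in polar coordinates, we obtain
\begin{align}
\int_{B(x,r)}|f(2x-w)+f(w)|\,dw&\le2r^2\,\lca(x,r),\label{e:odd}\\
\int_{B(0,r)}|f(x+e^{i\theta}w)-f(x+w)|\,dw&\le2r^2\big(\lca(x,r)+|\theta|\big).\label{e:rot}
\end{align}
We measure how far a vector $v$ is from being a period of $f$ by
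$$\omega_R(v)=\int_{B(0,R)}|f(w+v)-f(w)|\,dw.$$
This is nondecreasing in $R$, and the triangle inequality gives
\begin{equation}\label{e:subadd}
\omega_R(v+v')\le\omega_R(v)+\omega_{R+|v|}(v').
\end{equation}
The next lemma says that two centres of symmetry produce a period, and that a period can be rotated slightly.

\begin{lemma}\label{l:period}
If $|y|\le1$, $|v|\le4$ and $\theta\in\R$, then
\begin{align}
\omega_{11}(2y)&\lesssim\lca(0,12)+\lca(y,12),\label{e:period}\\
\omega_7(e^{i\theta}v)&\lesssim\omega_7(v)+|\theta|+\lca(0,12).\label{e:turn}
\end{align}
\end{lemma}

\begin{proof}
For \eqref{e:period}, write
$$f(w+2y)-f(w)=\big[f(2y+w)+f(-w)\big]-\big[f(-w)+f(w)\big]$$
and apply \eqref{e:odd} at $y$ and at $0$ with $r=12$, noting that $B(0,11)\subset B(y,12)$. For \eqref{e:turn}, a change of variables gives
\begin{align*}
\omega_7(e^{i\theta}v)&=\int_{B(0,7)}\big|f(e^{i\theta}(w+v))-f(e^{i\theta}w)\big|\,dw\\
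&\le\omega_7(v)+2\int_{B(0,12)}|f(e^{i\theta}w)-f(w)|\,dw,
\end{align*}
and we apply \eqref{e:rot}.
\end{proof}

\section{Proof of Main Lemma \ref{l:main1}}

\subsection{Two points}
To prove (1), we may assume that $x=0$, $r=1$, and that $y=d\in(0,1]$ is real. Set
$$\kappa=\lca(0,12)+\lca(d,12),\qquad\eta=d^{1/2}+\kappa/d.$$
We must show that $\int_{B(0,1)}|f\mp h|\,dw\lesssim\eta$ for one choice of sign.

We first estimate the effect of an arbitrary horizontal translation. Let $0<t<4$, let $k$ be the least integer with $4kd\ge t$, and put $v=2kd$. Then $t\le2v<t+4d$, so $v<4$ and $k<2/d$. By \eqref{e:subadd} and \eqref{e:period},
$$\omega_7(v)\le k\,\omega_{11}(2d)\lesssim\kappa/d.$$
Define $\theta\in[0,\pi/2)$ by $\cos\theta=t/(2v)$. Then
$$t=e^{i\theta}v+e^{-i\theta}v\qquad\text{and}\qquad\theta^2\lesssim1-\cos\theta\le4d/t.$$
So \eqref{e:subadd} and \eqref{e:turn} yield
$$\omega_3(t)\le\omega_7(e^{i\theta}v)+\omega_7(e^{-i\theta}v)\lesssim(d/t)^{1/2}+\kappa/d.$$
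It follows that $f$ is close to a function of the height alone. Indeed, let $Q=(-2,2)^2\subset B(0,3)$ and $g(s)=\frac14\int_{-2}^2f(t+is)\,dt$. Then
\begin{equation}\label{e:height}
\begin{split}
\int_Q|f(w)-g(\im w)|\,dw&\le\frac14\int_{(-2,2)^3}|f(t+is)-f(t'+is)|\,dt\,dt'\,ds\\
&\le\frac12\int_0^4\omega_3(t)\,dt\lesssim\eta.
\end{split}
\end{equation}

A single circle now suffices to identify $g$. By \eqref{e:height} and the bound $\lca(0,2)\lesssim\kappa\le\eta$,
$$\int_1^2\Big(\sigma(0,\rho)+\int_0^{2\pi}|f(\rho e^{i\theta})-g(\rho\sin\theta)|\,d\theta\Big)\,d\rho\lesssim\eta.$$
Hence there are $\rho\in(1,2)$ and $\alpha\in\R$ such that
\begin{equation}\label{e:circle}
\int_0^{2\pi}\big|g(\rho\sin\theta)-\sgn\sin(\theta-\alpha)\big|\,d\theta\lesssim\eta.
\end{equation}
Replacing $f$ by $-f$ if necessary, we may take $|\alpha|\le\pi/2$. The substitution $\theta\mapsto\pi-\theta$ shows that \eqref{e:circle} also holds with $-\alpha$ in place of $\alpha$. The case of equality in \eqref{e:shift} then gives $|\alpha|\lesssim\eta$, and so \eqref{e:circle} holds with $0$ in place of $\alpha$. Restricting to $|\theta|<\pi/2$ and substituting $s=\rho\sin\theta$, for which $ds\le2\,d\theta$, we get
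$$\int_{-1}^1|g(s)-\sgn s|\,ds\lesssim\eta.$$
Together with \eqref{e:height}, this proves (1).

\subsection{Three points}
Let $\lambda\in(0,1/4)$ be a small absolute constant, chosen below, and set $K=12/\lambda$. The right hand side of (2) is nondecreasing in $d$. So, after relabelling the points, we may assume that $d=\diam\{x,y,z\}=|x-y|>0$. After a similarity, $x=0$ and $d=\lambda$. We must then show that
$$\area(0,y,z)\lesssim\kappa,\qquad\text{where now }\kappa=\lca(0,12)+\lca(y,12)+\lca(z,12).$$
The area is at most $\lambda^2$, so we may suppose that $\kappa\le\lambda^2$. Then, after a rotation about $0$, part (1) with $r=1$ gives
\begin{equation}\label{e:close}
\int_{B(0,1)}|f-h|\,dw\le C\lambda^{1/2},
\end{equation}
with $C$ independent of $\lambda$.

Fix a real function $\varphi\in C_c^\infty(B(0,1/2))$ whose integral along the real axis is $1$, and let $u=f*\varphi$. Write $\partial_2$ for the vertical derivative. Integration by parts gives $\partial_2(h*\varphi)(0)=2$, so $|\partial_2u(0)-2|\le C\|\nabla\varphi\|_\infty\lambda^{1/2}$ by \eqref{e:close}. Also $\|\nabla^2u\|_\infty\le\|\nabla^2\varphi\|_1$. We can therefore fix $\lambda$ so small that $\partial_2u\ge1$ on $\overline{B(0,4\lambda)}$. Then the vector
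$$N=\int_0^1\!\!\int_0^1\nabla u(2sy+2tz)\,ds\,dt$$
satisfies $|N|\ge1$. Integrating first in $s$ and using \eqref{e:period}, we find
$$2\,|N\cdot y|=\Big|\int_0^1\big(u(2tz+2y)-u(2tz)\big)\,dt\Big|\le\|\varphi\|_\infty\,\omega_1(2y)\lesssim\kappa.$$
Integrating first in $t$, we find in the same way that $|N\cdot z|\lesssim\kappa$. So the triangle lies in a strip orthogonal to $N$ of width $\lesssim\kappa$. Its diameter is less than $1$, and hence its area is $\lesssim\kappa$. This proves (2).\qed

\part*{Part II: From thin triangles to rectifiability}

\section{Construction of a Lipschitz graph}

We turn to Main Lemma \ref{l:main2}. It is trivial if $E$ has at most one point, so after a similarity we may assume that $\diam E=1$ and $0,1\in E$. For a closed interval $I\subset[0,1]$, let
$$E(I)=\{w\in E:\re w\in I\}.$$
Then $E([0,1])=E$. For $p\in E$, define
$$e_I(p)=\int_{4K|I|}^{5K|I|}\lca(p,s)^2\,ds,\qquad W_I(p)=\int_0^{5K|I|}\lca(p,s)^2\,ds.$$
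We shall see that $e_I(p)$ is the cost of using $p$ as a vertex at scale $|I|$, while $W_I(p)$ pays for using it at all smaller scales as well. By Lemma \ref{l:smooth}, $W_I$ is continuous. By the monotonicity of $s^2\lca(p,s)$ and \eqref{e:small},
\begin{equation}\label{e:cost}
|I|\,\lca(p,4K|I|)^2\lesssim e_I(p)\le W_I(p)\lesssim\delta^2|I|.
\end{equation}

We build a tree of closed intervals $I\subset[0,1]$. Each comes with a \emph{chord} $[x_I,y_I]$, where $x_I,y_I\in E$ project to the left and right endpoints of $I$. The slope of the chord is denoted by $m_I$. The root is $[0,1]$, with $x_I=0$ and $y_I=1$. An interval $I$ of the tree is treated as follows.
\begin{itemize}
\item If $|m_I|>1/10$, we stop and write $I\in\BA$ (big angle).
\item If $|m_I|\le1/10$ and $E(\frac15I)=\varnothing$, we stop and write $I\in\Gap$.
\item Otherwise we write $I\in\Good$, and we choose a point $z_I$ that minimizes $W_I$ on the compact set $E(\frac35I)$. We split $I$ at $\re z_I$ into two children, with chords $[x_I,z_I]$ and $[z_I,y_I]$.
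\end{itemize}
Each child $J$ of $I$ satisfies
\begin{equation}\label{e:child}
\tfrac15|I|\le|J|\le\tfrac45|I|.
\end{equation}
The endpoints of the chords are called \emph{vertices}. Let $\PP_n$ consist of the intervals of generation $n$ and the stopped intervals of earlier generations. These intervals cover $[0,1]$ and have disjoint interiors, and their chords form a polygonal graph over $[0,1]$. For $w\in E(I)$, let $\Delta_I(w)$ be the signed vertical displacement of $w$ from the chord of $I$.

\begin{lemma}\label{l:flat}
If $\delta$ is small enough, then every interval $I$ of the tree has the following properties.
\begin{enumerate}
\item[(a)] $\diam E(I)\le2|I|$.
\item[(b)] $\Delta_I(w)^2/|I|\lesssim e_I(x_I)+e_I(y_I)+e_I(w)$ for all $w\in E(I)$.
\item[(c)] If $I\notin\BA$, then $\diam E(J)\le1.01|J|+0.02|I|$ for all closed intervals $J\subset I$.
\end{enumerate}
\end{lemma}

\begin{proof}
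The root satisfies (a). Suppose that $I$ does. Since $\area(x_I,y_I,w)=\frac12|I|\,|\Delta_I(w)|$, property (b) follows from Main Lemma \ref{l:main1}(2) with $d=4|I|$ and from \eqref{e:cost}. By (b) and \eqref{e:cost}, $|\Delta_I|\lesssim\delta|I|$ on $E(I)$, so $|\Delta_I|\le0.01|I|$ there if $\delta$ is small. If $I\notin\BA$, the part of the chord over $J$ has length at most $1.01|J|$, and (c) follows. Finally, (c) and \eqref{e:child} give (a) for the children of $I$.
\end{proof}

\begin{lemma}\label{l:graph}
There is a Lipschitz graph $\Lambda$ such that $E\subset\Lambda\cup\bigcup_{I\in\BA\cup\Gap}E(I)$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:flat}(a), every chord has $|m_I|\le2$. Any two vertices lie on the polygonal graph of $\PP_n$ for large $n$. So all the vertices lie on the graph $\Lambda$ of a $2$-Lipschitz function $\R\to\R$. If $w\in E$ lies over no stopped interval, then $w\in E(I)$ for arbitrarily short $I\in\Good$. For these, $|w-x_I|\le2|I|$. As $\Lambda$ is closed, $w\in\Lambda$.
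\end{proof}

\section{Small total length of $\BA$}

\subsection{The cost of the vertices}
The next lemma is the reason for testing for gaps on $\frac15I$ but minimizing over $\frac35I$.

\begin{lemma}\label{l:pack}
We have $\sum_{I\in\Good}W_I(z_I)\lesssim\delta^2$.
\end{lemma}

\begin{proof}
The sum equals
$$5\int_0^1\sum_{I\in\Good:\;t\in\frac15I}\frac{W_I(z_I)}{|I|}\,dt,$$
so it suffices to bound the finite partial sums of the integrand for each fixed $t$. Take finitely many good intervals $I_j$ with $t\in\frac15I_j$. They are nested, say $I_1\supsetneq\dots\supsetneq I_n$. Since $I_n$ is good, there is a point $p\in E(\frac15I_n)$. For every $j$ we have $|\re p-t|\le\frac15|I_n|\le\frac15|I_j|$, and so $p\in E(\frac35I_j)$. Thus the same point $p$ was a competitor in the choice of every $z_{I_j}$, and
$$\sum_{j=1}^n\frac{W_{I_j}(z_{I_j})}{|I_j|}\le\sum_{j=1}^n\frac{W_{I_j}(p)}{|I_j|}
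=\int_0^{5K}\lca(p,s)^2\sum_{j:\;5K|I_j|>s}\frac1{|I_j|}\,ds.$$
By \eqref{e:child} the last sum is at most $25K/s$. So \eqref{e:small} bounds the integral by $25K\delta^2$.
\end{proof}

\subsection{The slopes of the chords}

\begin{lemma}\label{l:BA}
We have $\sum_{I\in\BA}|I|\lesssim\delta^2$.
\end{lemma}

\begin{proof}
Let $I\in\Good$ have left and right children $I'$ and $I''$, and write $\Delta=\Delta_I(z_I)$. Then $m_{I'}=m_I+\Delta/|I'|$ and $m_{I''}=m_I-\Delta/|I''|$. Hence
$$m_{I'}^2|I'|+m_{I''}^2|I''|-m_I^2|I|=\frac{\Delta^2}{|I'|}+\frac{\Delta^2}{|I''|}\le\frac{10\Delta^2}{|I|}.$$
The chord of the root is horizontal. Summing over the good intervals of generation less than $n$ and using Lemma \ref{l:flat}(b), we obtain
\begin{equation}\label{e:energy}
\sum_{I\in\PP_n}m_I^2|I|\lesssim\sum_{J\in\Good}\big(e_J(x_J)+e_J(y_J)+e_J(z_J)\big).
\end{equation}

We group the terms on the right by vertex. A vertex other than $0$ and $1$ equals $z_I$ for exactly one $I\in\Good$. It occurs only in the terms where $J=I$, or where $J$ is a descendant of $I$ with $\re z_I$ as an endpoint. These intervals form two decreasing chains starting at $I$. Along each chain, the intervals $(4K|J|,5K|J|)$ are pairwise disjoint, by \eqref{e:child}. So $z_I$ contributes at most $2W_I(z_I)$. In the same way, each $p\in\{0,1\}$ contributes at most $W_{[0,1]}(p)\lesssim\delta^2$.

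By Lemma \ref{l:pack}, the right hand side of \eqref{e:energy} is therefore $\lesssim\delta^2$. Each $I\in\BA$ has $m_I^2>1/100$ and belongs to $\PP_n$ for all large $n$. Letting $n\to\infty$ finishes the proof.
\end{proof}

\subsection{Proof of Main Lemma \ref{l:main2}}
Take $\Lambda$ from Lemma \ref{l:graph}. If $I\in\Gap$, then $E(I)=E(J_1)\cup E(J_2)$, where $J_1,J_2$ are the closures of the components of $I\setminus\frac15I$. Both have length $0.4|I|$, so Lemma \ref{l:flat}(c) gives
$$\diam E(J_1)+\diam E(J_2)\le2\,(0.404+0.02)\,|I|\le0.85\,|I|.$$
Let $\{E_i\}$ consist of these two sets for each $I\in\Gap$, together with the sets $E(I)$ for $I\in\BA$. Then $E\subset\Lambda\cup\bigcup_iE_i$. The stopped intervals have disjoint interiors, so Lemmas \ref{l:flat}(a) and \ref{l:BA} give
$$\sum_i\diam E_i\le0.85\sum_{I\in\Gap}|I|+2\sum_{I\in\BA}|I|\le0.85+C\delta^2\le\frac9{10},$$
provided that $\delta$ is small enough. This proves Main Lemma \ref{l:main2}, and with it Theorem \ref{t:main}.\qed

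\end{document}
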